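\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ee}{\mathbf e}
\newcommand{\db}{\bar\partial}
\newcommand{\Orth}{\mathrm O}
\newcommand{\tO}{\widetilde{\mathrm O}^+}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}
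\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Special cycles in coherent cohomology]{Special cycles in the coherent cohomology of orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F55, 11F27, 11F46, 14G35, 13H10}
\keywords{Special cycles, Coherent cohomology, Singular theta lifts, Converse theorems, Cohen--Macaulay rings}

\begin{abstract}
A special cycle of codimension $r$ on an orthogonal modular variety of dimension $n$ has residue classes in the degree $r$ cohomology of powers of the Hodge bundle. We prove that the generating series of these classes are Siegel cusp forms of weight $(n/2,\dots,n/2,n/2-j)$, for every even lattice and in every codimension. For lattices splitting two hyperbolic planes we find all relations in codimension one. This solves the converse problem for Borcherds' meromorphic additive lift on such lattices. We also show that residue classes can be nonzero in each degree up to $n-2$. As an application, the ring of modular forms on the moduli space of polarized K3 surfaces is not Cohen--Macaulay, whatever the degree and the level.
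\end{abstract}

\maketitle

\section{Introduction}

\subsection{Special cycles and polar parts}
Hirzebruch and Zagier \cite{HZ76} discovered that the modular curves on a Hilbert modular surface behave like the Fourier coefficients of a modular form. Kudla and Millson \cite{KM90} extended this to the Betti classes of special cycles of any codimension, and Funke and Millson \cite{FM06} allowed coefficients in local systems. Kudla \cite{Kud04} conjectured that on orthogonal Shimura varieties the statement holds in Chow groups. This was proved by Borcherds \cite{Bor99} for divisors, and by Zhang \cite{Zha09} and Bruinier--Westerholt-Raum \cite{BR15} in general. A recent account of the subject is \cite{GT26}.

For divisors, these theorems concern the construction of modular forms with prescribed zeros. The additive counterpart is the Mittag-Leffler problem, which asks for a modular form of weight $k$ with a prescribed polar part. Its obstruction lies in $H^1(X,\cL^k)$, where $X$ is the modular variety and $\cL$ is the Hodge bundle. Polar parts along cycles of codimension $r$ lead to $H^r(X,\cL^k)$ in the same way. The weights of interest are $0<k<\dim X$. They are singular, in the sense that $\cL^k$ does not occur in the Hodge decomposition of any algebraic local system, so the results above do not apply to them. The problem of this paper is to find the relations among special cycles in these groups.

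Let $L$ be an even lattice of signature $(n,2)$, $n\geq3$, with dual $L'$ and symmetric domain $\cD$. Let $\Gamma$ have finite index in the discriminant kernel $\tO(L)$ and put $X_\Gamma=\Gamma\backslash\cD$. For $x\in(L')^r$ we write $Q(x)=\frac12((x_a,x_b))_{a,b}$. Given a positive definite matrix $T$, a coset $\mu\in(L'/L)^r$ and an integer $j\geq0$, consider the current
\begin{equation}\label{eq:intro}
\cR_j(T,\mu;s)=\sum_{\substack{x\in\mu\\ Q(x)=T}}\ \sum_{a_1+\dots+a_r=j}s_1^{a_1}\cdots s_r^{a_r}\;
\db\frac1{(x_1,Z)^{a_1+1}}\wedge\dots\wedge\db\frac1{(x_r,Z)^{a_r+1}} .
\end{equation}
Here $Z$ is the variable on the cone over $\cD$ and $s\in\CC^r$ is an auxiliary variable. This current is supported on the special cycle of index $(T,\mu)$. We call $[\cR_j(T,\mu;s)]\in H^r(X_\Gamma,\cL^{r+j})$ a \emph{residue class}.

Let $S_{r,j}(L)$ be the space of Siegel cusp forms of degree $r$ and weight $(n/2,\dots,n/2,n/2-j)$ for the Weil representation of $L$ (see \S\ref{subsec:Siegel}). The following is the analogue of Kudla's conjecture for residue classes.

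\begin{theorem}\label{MTH1}
Let $1\leq r\leq n$ and $j\geq0$. For every continuous linear functional $\Lambda$ on $H^r(X_\Gamma,\cL^{r+j})$, the series
$$
\sum_{\mu\in(L'/L)^r}\ \sum_{T>0}\Lambda\big([\cR_j(T,\mu;s)]\big)\,e^{2\pi i\tr(T\tau)}\,\fe_\mu
$$
converges and belongs to $S_{r,j}(L)$. If $r\leq n-3$, then all functionals are continuous, and the residue classes satisfy every linear relation that holds among the Fourier coefficients of $S_{r,j}(L)$.
\end{theorem}

In contrast with Kudla's series, there are no degenerate terms, and for $j=0$ the weight is $n/2$ instead of $n/2+1$.

The proof follows the strategy of Kudla--Millson \cite{KM90}, with the Dolbeault complex in place of the de Rham complex. Related constructions for unitary groups are due to Tong and Wang \cite{TW83}. We replace each residue current by a smooth form of Gaussian shape, as Mathai and Quillen \cite{MQ86} do for the Thom class. The sum of these forms over the lattice turns out to be a Siegel theta series with pluriharmonic coefficients.

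\subsection{The converse problem for additive lifts}
Borcherds' singular theta correspondence \cite{Bor98} produces two kinds of meromorphic modular forms: infinite products, and additive lifts of weight $k$ with poles of order $k$. He asked in \cite[Problem 16.10]{Bor98} whether the correspondence can be reversed. For products this was answered by Bruinier \cite{Bru02} when $L$ splits two hyperbolic planes $U$, and the hypothesis has since been weakened (see \cite{Bru14,Met25}). We answer the question for additive lifts on lattices $2U\oplus L_0$.

A meromorphic function is said to have \emph{polar part} $\sum_xc_x(x,Z)^{-k}$ if, near each point, it becomes holomorphic after subtracting the terms which are singular at that point. We write $\rho_L$ for the Weil representation in degree one.

\begin{theorem}\label{MTH2}
Let $L=2U\oplus L_0$ and $k\geq1$. Let $c(m,\mu)=(-1)^kc(m,-\mu)$ be complex numbers, almost all zero, indexed by $\mu\in L'/L$ and positive $m\in Q(\mu)+\ZZ$. The following are equivalent.
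\begin{enumerate}
\item $\sum c(m,\mu)[\cR_{k-1}(m,\mu;1)]=0$ in $H^1(X_\Gamma,\cL^k)$.
\item Some meromorphic modular form of weight $k$ for $\Gamma$ has polar part
$$\sum_{x\in L',\ Q(x)>0}c(Q(x),x)\,(x,Z)^{-k}.$$
\item $\sum c(m,\mu)q^{-m}\fe_\mu$ is the principal part of a weakly holomorphic modular form of weight $k+1-n/2$ for $\bar\rho_L$.
\item $\sum c(m,\mu)a(m,\mu)=0$ for every cusp form $\sum a(m,\mu)q^m\fe_\mu$ of weight $n/2+1-k$ for $\rho_L$.
\end{enumerate}
Every form as in $(2)$ is the sum of an additive lift and a holomorphic modular form.
\end{theorem}

When the weight is small and the poles lie on disjoint hyperplanes, no assumption on the shape of the polar part is needed (Corollary \ref{cor:disjoint}).

\subsection{Nonvanishing in higher codimension}
For $j=0$ we can compute the residue classes near a one-dimensional cusp. The answer is given by theta series of definite lattices, as it is for local Picard groups \cite{BF01} and for the boundary values of Kudla--Millson classes \cite{FM13}.

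\begin{theorem}\label{MTH3}
Let $L=2U\oplus L_0$, $\Gamma=\tO(L)$ and $1\leq r\leq n-2$.
\begin{enumerate}
\item There is a continuous linear map $\res\colon H^r(X_\Gamma,\cL^r)\to\bigwedge^r(L_0\otimes\CC)$ such that
$$
\res[\cR_0(T,\mu)]=\sum_{\ell\in\mu\cap(L_0')^r,\ Q(\ell)=T}\ell_1\wedge\dots\wedge\ell_r .
$$
\item If all inner products in $L_0$ are divisible by $3$, then some residue class in $H^r(X_\Gamma,\cL^r)$ is nonzero.
\item If $L$ is unimodular and $n\geq4r+10$, then the relations in Theorem \ref{MTH1} are the only ones. Thus the residue classes in $H^r(X_\Gamma,\cL^r)$ span a space dual to $S_{n/2}(\mathrm{Sp}_{2r}(\ZZ))$.
\end{enumerate}
\end{theorem}

\subsection{The Cohen--Macaulay problem}
The question of which rings of modular forms are Cohen--Macaulay goes back to Eichler \cite{Eic71}. Negative answers were given by Freitag \cite{Fre72} and Tsuyumine \cite{Tsu86} for many Hilbert and Siegel modular groups. On the other hand, the ring for the full group of $2U\oplus2E_8$ is a ring of $\mathrm{SL}_2$-invariants \cite{NU22}, so it is Cohen--Macaulay by \cite{HR74}. We show that this property is lost as soon as anything is added to the lattice.

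\begin{theorem}\label{MTH4}
Let $L=2U\oplus2E_8\oplus N$, where $N\neq0$ is even and positive definite, and let $\Gamma$ be any subgroup of finite index in $\Orth^+(L)$. Then $H^1(X_\Gamma,\cL^2)\neq0$, and the ring $M_*(\Gamma)$ of modular forms does not satisfy Serre's condition $(S_3)$. In particular, it is not Cohen--Macaulay.
\end{theorem}

The ring is normal, so it does satisfy $(S_2)$. The choice $N=\langle2d\rangle$ gives the moduli space of K3 surfaces of degree $2d$, and $N=A_2$ gives the period space of cubic fourfolds. The theorem also covers all even unimodular lattices with $n\geq26$.

\subsection{Outline of the paper}
In \S\ref{sec:classes} we define the residue classes and the relevant Siegel modular forms. Theorem \ref{MTH1} is proved in \S\ref{sec:modularity}. In \S\ref{sec:cusp} we describe the hyperplanes near a cusp and prove Theorem \ref{MTH3}. Theorems \ref{MTH2} and \ref{MTH4} are proved in \S\ref{sec:converse} and \S\ref{sec:CM}.

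We do not decide whether the residue classes span the cohomology. We also leave open whether the relations in Theorem \ref{MTH1} are complete beyond the cases treated below, in particular when $r\geq2$ and $j\geq1$.

\section{Residue classes of special cycles}\label{sec:classes}
This section fixes the notation and gives the precise meaning of \eqref{eq:intro}.

\subsection{Coherent cohomology}
Put $V=L\otimes\RR$. Let $\cA$ be one of the two components of
$$
\{Z\in V\otimes\CC:\ (Z,Z)=0,\ (Z,\bar Z)<0\},
$$
and let $\cD=\cA/\CC^\times$. The group $\Orth^+(L)$ consists of the isometries of $L$ which preserve $\cA$, and $\tO(L)$ is the kernel of its action on $L'/L$. Sections of $\cL^k$ are functions on $\cA$ with $F(tZ)=t^{-k}F(Z)$. All modular forms on $\cD$ have trivial character.

For $\Gamma$ of finite index in $\Orth^+(L)$, we define $H^r(X_\Gamma,\cL^k)$ as the $\db$-cohomology of smooth $\Gamma$-invariant $(0,r)$-forms on $\cD$ with values in $\cL^k$. If $\Gamma'$ is a neat normal subgroup of finite index, this is the space of $\Gamma/\Gamma'$-invariants in the Dolbeault cohomology of the manifold $X_{\Gamma'}$. Hence it can also be computed with currents. A linear map on $H^r(X_\Gamma,\cL^k)$ is \emph{continuous} if the induced map on closed forms is continuous for the $C^\infty$ topology.

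\begin{lemma}\label{lem:finite}
Let $r\leq n-3$. Then $H^r(X_{\Gamma'},\cL^k)$ is finite dimensional and agrees with the Zariski cohomology. Every linear functional on $H^r(X_\Gamma,\cL^k)$ is continuous.
\end{lemma}
\begin{proof}
Let $\bar X$ be a projective variety and $B$ a closed subset of codimension at least $c$ with smooth complement. In degrees $r\leq c-2$, the cohomology of an algebraic vector bundle on $\bar X-B$ is finite dimensional and equal to its analytic cohomology (see \cite[Exp.~VIII]{SGA2} and \cite{Siu70}). For the Baily--Borel compactification \cite{BB66} we can take $c=n-1$. The last claim follows because a continuous linear map of Fr\'echet spaces with finite dimensional cokernel has closed image.
\end{proof}

\subsection{Residue currents}
For $x\in V^r$ and $Z\in\cA$ we define a positive number and two column vectors by
$$
\nu=-\tfrac12(Z,\bar Z),\qquad p=\big((x_a,Z)\big)_{a=1}^r,\qquad p^*=\big((x_a,\bar Z)/\nu\big)_{a=1}^r=\bar p/\nu .
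$$
The entries of $p$ are holomorphic sections of $\cL^{-1}$, and those of $p^*$ are smooth sections of $\cL$. Let $V_-$ be the negative plane spanned by $\re Z$ and $\im Z$, let $V_+=V_-^\perp$, and write $x=x_++x_-$. For a real symmetric matrix $v>0$ we have $p^\top vp^*=-2\tr(vQ(x_-))$. Therefore
\begin{equation}\label{eq:majorant}
\tr(vQ(x))+p^\top vp^*=\tr(vQ(x_+))-\tr(vQ(x_-))
\end{equation}
is a positive definite quadratic form in $x$.

Suppose that $x_1,\dots,x_r$ are linearly independent, and let $\cD_x=\{p=0\}\subset\cD$. At a point of $\cD_x$ all $x_a$ lie in $V_+$. Thus $\cD_x$ is empty unless $Q(x)>0$. The tangent space of $\cD$ is $V_+\otimes\CC$, so after choosing a local holomorphic section $Z$ of $\cA\to\cD$, the functions $p_1,\dots,p_r$ are part of a coordinate system near each point of $\cD_x$. In such coordinates we set
\begin{equation}\label{eq:residue}
\cR_j(x;s)=\pi^r\,\frac{(-s\cdot\partial_p)^j}{j!}\,\delta_0(p)\;d\bar p_1\wedge\dots\wedge d\bar p_r,
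\end{equation}
where $\delta_0$ is the Dirac distribution on $\CC^r$ and $s\cdot\partial_p=\sum s_a\,\partial/\partial p_a$. Away from $\cD_x$ we set $\cR_j(x;s)=0$. Since $\db(1/p)=\pi\delta_0\,d\bar p$ in one variable, \eqref{eq:residue} is the inner sum in \eqref{eq:intro}. Lemma \ref{lem:transgression} below will confirm that it is a globally defined closed current with values in $\cL^{r+j}$, which depends equivariantly on $x$.

\begin{definition}
For $T>0$ and $\mu\in(L'/L)^r$, the current $\cR_j(T,\mu;s)$ is the sum of $\cR_j(x;s)$ over all $x\in\mu$ with $Q(x)=T$. We omit $s$ when $j=0$.
\end{definition}

The sum is locally finite by \eqref{eq:majorant}. It is invariant under $\tO(L)$, and under $\Orth^+(L)$ if $\mu=0$.

\subsection{Siegel modular forms}\label{subsec:Siegel}
We write $\ee(M)=e^{2\pi i\tr M}$. The group $\mathrm{Sp}_{2r}(\ZZ)$ is generated by the translations $n(B)\colon\tau\mapsto\tau+B$ and the inversion $S\colon\tau\mapsto-\tau^{-1}$ of the Siegel upper half space $\HH_r$. We lift them to the metaplectic group with the square roots $1$ and $\sqrt{\det\tau}=\ee(r/8)\sqrt{\det(\tau/i)}$. The Weil representation on $\CC[(L'/L)^r]$ is given by
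$$
\rho_{L,r}(n(B))\fe_\mu=\ee(Q(\mu)B)\fe_\mu,\qquad
\rho_{L,r}(S)\fe_\mu=\frac{\ee(-r(n-2)/8)}{|L'/L|^{r/2}}\sum_{\mu'}\ee(-(\mu,\mu'))\fe_{\mu'} .
$$
Here $(x,y)$ denotes the matrix $((x_a,y_b))$. We abbreviate $\rho_L=\rho_{L,1}$.

The space $S_{r,j}(L)$ consists of the holomorphic functions $g\colon\HH_r\times\CC^r\to\CC[(L'/L)^r]$ which are homogeneous polynomials of degree $j$ in $s\in\CC^r$, have Fourier expansion supported on $T>0$, and satisfy
\begin{equation}\label{eq:law}
g\big(\gamma\tau;(c\tau+d)s\big)=\sqrt{\det(c\tau+d)}^{\,n}\,\rho_{L,r}(\gamma)\,g(\tau;s)
\end{equation}
for these generators $\gamma$, where $(c,d)$ is the lower block row of $\gamma$. For $r=1$ these are the cusp forms of weight $n/2-j$ for $\rho_L$.

\section{Modularity of the generating series}\label{sec:modularity}
We first find smooth representatives of the residue classes, and then sum them into a theta series.

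\subsection{Gaussian representatives}
Fix a real symmetric matrix $v>0$ and put $w=2\pi vp^*$. For $x\in V^r$ we define
\begin{equation}\label{eq:phi}
\varphi(x,v;s)=\frac{(s^\top w)^j}{j!}\,e^{-p^\top w}\;\db w_1\wedge\dots\wedge\db w_r .
\end{equation}
This is a smooth $(0,r)$-form on $\cD$ with values in $\cL^{r+j}$, and it depends equivariantly on $x$. It is $\db$-closed because $p$ is holomorphic. It vanishes identically if the $x_a$ are linearly dependent.

For $t>0$ let $\varphi^t=\varphi(x,tv;s)$ and
$$
\psi^t=t^{r+j-1}\,\frac{(s^\top w)^j}{j!}\,e^{-tp^\top w}\sum_{a=1}^r(-1)^{a-1}w_a\;\db w_1\wedge\dots\wedge\widehat{\db w_a}\wedge\dots\wedge\db w_r .
$$
By Euler's identity, both $\db\psi^t$ and $d\varphi^t/dt$ equal $\big((r+j)/t-p^\top w\big)\varphi^t$. Hence
\begin{equation}\label{eq:homotopy}
\frac{d}{dt}\varphi^t=\db\psi^t .
\end{equation}
The next lemma controls the limit $t\to\infty$.

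\begin{lemma}\label{lem:Gauss}
Let $A>0$ be a real symmetric matrix. Let $\nu$ be a smooth positive function on a neighborhood of $0\in\CC^r$, and let $g$ be a test function on this neighborhood. Then
$$
\det A\int\Big(\frac t\nu\Big)^{r+j}\frac{(s^\top A\bar p)^j}{j!}\,e^{-tp^\top A\bar p/\nu}\,g(p)\,dp
=\pi^r\,\frac{(s\cdot\partial_p)^jg}{j!}(0)+O(t^{-1/2}).
$$
For $g$ with fixed support, the implied constant is bounded by a multiple of the $C^{j+1}$-norm of $g$, locally uniformly in any smooth parameters on which $\nu$ depends.
\end{lemma}
\begin{proof}
Put $\Phi(p,\varrho)=g(p)\nu(p)^{-r-j}e^{-\varrho/\nu(p)}$ for $\varrho\geq0$. Its derivatives in $p,\bar p$ of order at most $j+1$ are $O(e^{-c\varrho})$ for some $c>0$. The substitution $p=t^{-1/2}\zeta$ turns the left side into
$$
t^{j/2}\det A\int\frac{(s^\top A\bar\zeta)^j}{j!}\,\Phi\big(t^{-1/2}\zeta,\ \zeta^\top A\bar\zeta\big)\,d\zeta .
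$$
Expand $\Phi$ to order $j$ in its first argument. The remainder contributes $O(t^{-1/2})$. By invariance under $\zeta\mapsto e^{i\theta}\zeta$, a monomial $\zeta^a\bar\zeta^b$ contributes only if $|a|-|b|=j$. Since $|a|+|b|\leq j$, this forces $b=0$ and $|a|=j$. For such $a$ and any constant $\nu>0$, the reproducing formula of the Fock space gives
$$
\det A\int\frac{(s^\top A\bar\zeta)^j}{j!}\,\zeta^a\,\nu^{-r-j}e^{-\zeta^\top A\bar\zeta/\nu}\,d\zeta=\pi^rs^a .
$$
This does not depend on $\nu$. After taking the derivative $\partial_p^a$ outside the integral, we therefore find that the main term is $\pi^r\sum_{|a|=j}s^a\,\partial_p^ag(0)/a!$, as claimed.
\end{proof}

\begin{lemma}\label{lem:transgression}
Let $x_1,\dots,x_r$ be linearly independent. In the sense of currents, $\varphi^t$ tends to $\cR_j(x;s)$ as $t\to\infty$, the integral $\Psi(x)=\int_1^\infty\psi^t\,dt$ converges, and
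$$
\cR_j(x;s)-\varphi(x,v;s)=\db\Psi(x).
$$
\end{lemma}
\begin{proof}
Away from $\cD_x$ we have $p^\top w>0$, so $\varphi^t$ and $\psi^t$ decay exponentially in $t$. Near a point of $\cD_x$ we complete $p$ to a coordinate system. With $A=2\pi v$ we have $w=A\bar p/\nu$, and so
$$
\db w_1\wedge\dots\wedge\db w_r=\frac{\det A}{\nu^r}\Big(d\bar p_1\wedge\dots\wedge d\bar p_r+\sum_a\bar p_a\beta_a\Big)
$$
with smooth forms $\beta_a$. Pair $\varphi^t$ with a test form and apply Lemma \ref{lem:Gauss}, treating the remaining coordinates as parameters. The first term in the bracket gives \eqref{eq:residue}. The other terms give $O(t^{-1/2})$, since $(s\cdot\partial_p)^j(\bar p_ag)$ vanishes at $p=0$.

Every term of $t\psi^t$ also contains one of these extra factors $\bar p_a$. Thus the pairing of $\psi^t$ with a test form is $O(t^{-3/2})$, and $\Psi(x)$ exists. The identity follows by integrating \eqref{eq:homotopy}.
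\end{proof}

For an arbitrary symmetric matrix $T$ we put
$$
\theta_{T,\mu}(v;s)=\sum_{x\in\mu,\ Q(x)=T}\varphi(x,v;s).
$$

\begin{lemma}\label{lem:coefficients}
The form $\theta_{T,\mu}(v;s)$ is smooth, closed and $\Gamma$-invariant. Its class is $[\cR_j(T,\mu;s)]$ if $T>0$, and is zero otherwise.
\end{lemma}
\begin{proof}
Only linearly independent tuples contribute. Fix a compact subset of $\cD$ and a norm on $V^r$. By \eqref{eq:majorant} there is $c>0$ such that $p^\top w\geq c\|x\|^2$ on this set, for all but finitely many $x$ in the sum. For these $x$, the forms $\varphi(x,v;s)$ and $\Psi(x)$ are smooth there. Each of their derivatives is bounded by a polynomial in $\|x\|$ times $e^{-c\|x\|^2}$.

Hence $\theta_{T,\mu}$ is smooth and $\sum_x\Psi(x)$ is a $\Gamma$-invariant current. We now sum the identity of Lemma \ref{lem:transgression}, recalling that $\cR_j(x;s)=0$ unless $Q(x)>0$.
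\end{proof}

\subsection{The theta series}
For $\tau\in\HH_r$ with imaginary part $v$, define
$$
\theta(\tau;s)=\sum_{x\in(L')^r}\varphi(x,v;s)\,\ee(Q(x)\tau)\,\fe_x=\sum_{T,\mu}\theta_{T,\mu}(v;s)\,\ee(T\tau)\,\fe_\mu .
$$
By \eqref{eq:majorant}, this converges absolutely in the $C^\infty$ topology on $\cD$, locally uniformly in $\tau$.

\begin{lemma}\label{lem:theta}
The series $\theta(\tau;s)$ satisfies \eqref{eq:law}.
\end{lemma}
\begin{proof}
Only the inversion needs an argument. We have
$$
\db p_a^*=\frac{(x_a,d\bar Z)}{\nu}+\frac{(x_a,\bar Z)(Z,d\bar Z)}{2\nu^2}.
$$
As a complex linear function of $x_a$, this vanishes at $x_a=Z$ and at $x_a=\bar Z$. So it depends only on the component of $x_a$ in $V_+$. Fix $Z$ and evaluate $\varphi$ on $r$ tangent vectors. The summand of $\theta$ then takes the form
$$
f_\tau(x;s)=\det(v)\,P(x_+)\,\big(s^\top v\,p^*(x_-)\big)^j\,\ee\big(Q(x_+)\tau+Q(x_-)\bar\tau\big),
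$$
where $P$ is an alternating multilinear form on $V_+^r$ which does not depend on $\tau$.

The polynomial $P$ is pluriharmonic because it is alternating and multilinear. Any polynomial in $p^*$ is pluriharmonic on $V_-^r$ because $\bar Z$ is isotropic. The mean of a pluriharmonic polynomial against a Gaussian of the above shape is its value at the stationary point. Thus, for any polynomial $h$,
\begin{align*}
\int_{V_+^r}P(x)\,\ee\big(-Q(x)\tau^{-1}+(x,y)\big)\,dx&=\det(\tau/i)^{n/2}\det(\tau)\,P(y)\,\ee(Q(y)\tau),\\
\int_{V_-^r}h(p^*(x))\,\ee\big(-Q(x)\bar\tau^{-1}+(x,y)\big)\,dx&=\det(i\bar\tau)\,h\big(\bar\tau p^*(y)\big)\,\ee(Q(y)\bar\tau).
\end{align*}
The imaginary part of $-\tau^{-1}$ is $\tau^{-1}v\bar\tau^{-1}$. Multiplying the two formulas, we obtain
$$
\int_{V^r}f_{-\tau^{-1}}(x;\tau s)\,\ee((x,y))\,dx=i^r\det(\tau/i)^{n/2}f_\tau(y;s).
$$
The factor on the right equals $\ee(-r(n-2)/8)\sqrt{\det\tau}^{\,n}$. Poisson summation over each coset of $L^r$ now gives \eqref{eq:law} for $\gamma=S$.
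\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH1}]
Since $\Lambda$ is continuous, it can be applied to the series $\sum\theta_{T,\mu}\,\ee(T\tau)\fe_\mu$ term by term, and the result converges locally uniformly in $\tau$. By Lemma \ref{lem:coefficients}, the result is the series in the theorem. In particular it is holomorphic and supported on $T>0$. It satisfies \eqref{eq:law} by Lemma \ref{lem:theta}. The last assertion follows from Lemma \ref{lem:finite}.
\end{proof}

\section{Residue classes near a cusp}\label{sec:cusp}
In this section and the next, $L=2U\oplus L_0$.

\subsection{Hyperplanes in the tube domain}
Choose bases $e_1,f_1$ and $e,f$ of the two hyperbolic planes, consisting of isotropic vectors with $(e_1,f_1)=(e,f)=-1$. Put $K=\ZZ e\oplus\ZZ f\oplus L_0$. The section
$$
Z=f_1+z+Q(z)e_1,\qquad z=\sigma f+\omega e+\fz\in K\otimes\CC,\quad\fz\in L_0\otimes\CC,
$$
trivializes $\cL$. It identifies $\cD$ with the tube $\{y=\im z\in\cC\}$ over the cone $\cC$ defined by $Q(y)<0$ and $h:=\im\sigma>0$. For $x=ae_1+bf_1+\xi$ with $\xi\in K'$ we have
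\begin{equation}\label{eq:xZ}
(x,Z)=(\xi,z)-a-bQ(z).
\end{equation}

The group $\tO(L)$ contains the translations of $z$ by $K$. For isotropic $e'\in K$ and $u\in K$ orthogonal to $e'$, it also contains the Eichler transvection
\begin{equation}\label{eq:Eichler}
E_{e',u}(z)=z+(z,e')u-(z,u)e'-Q(u)(z,e')e'.
\end{equation}
All these maps preserve the trivialization of $\cL$. For $M>0$ we put
$$
\cC_M=\{y\in\cC:\ |Q(y)|>M\},\qquad\cC'_M=\{y\in\cC:\ |Q(y)|>M\max(1,h^2)\}.
$$

\begin{lemma}\label{lem:walls}
Let $x=ae_1+bf_1+\xi\in L'$ satisfy $0<Q(x)\leq M$, and let $z\in\cD_x$. If $y\in\cC_M$, then $b=0$. If $y\in\cC_M'$, then also $(\xi,e)=0$.
\end{lemma}
\begin{proof}
Suppose $b\neq0$. Then $(x,Z)=0$ reads $Q(z-\xi/b)=Q(x)/b^2$. Writing $z-\xi/b=x'+iy$, we get $(x',y)=0$ and $Q(x')-Q(y)=Q(x)/b^2$. Since $y^\perp\subset K\otimes\RR$ is positive definite, $|Q(y)|\leq M$.

Now suppose $b=0$ and $\beta=-(\xi,e)\neq0$. Then $(\xi,y)=0$. The vector $y-(h/\beta)\xi$ is orthogonal to $e$, so it has nonnegative norm. This gives $|Q(y)|\leq h^2Q(\xi)/\beta^2\leq Mh^2$.
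\end{proof}

\subsection{The proof of Theorem \ref{MTH3}}
We use Böcherer's solution of the basis problem \cite{Boe85,Boe89} in the following form. If $8\mid m$ and $m\geq4r+8$, then $S_{m/2+1}(\mathrm{Sp}_{2r}(\ZZ))$ is spanned by the theta series
\begin{equation}\label{eq:alternating}
\sum_{\ell\in L_0^r}P(\ell_1\wedge\dots\wedge\ell_r)\,\ee(Q(\ell)\tau),
\end{equation}
where $L_0$ runs through the positive definite even unimodular lattices of rank $m$ and $P$ through the linear forms on $\bigwedge^r(L_0\otimes\CC)$.

\begin{proof}[Proof of Theorem \ref{MTH3}]
(1) Choose real linear coordinates on $K\otimes\RR$. For an invariant form or current $\alpha=\sum\alpha_I\,d\bar z_I$ of degree $r$, let $\alpha_I^0(y)$ be the mean of $\alpha_I$ over $\re z\in(K\otimes\RR)/K$, and put
$$
\alpha^0=(-2i)^r\sum\alpha^0_I\,dy_I .
$$
Then $(\db\alpha)^0=d(\alpha^0)$, and $\alpha^0$ is invariant under $E_{e,u}$ for $u\in L_0$. In the coordinates $h$, $Q(y)$ and $\eta=\im\fz/h$ on $\cC$, this map fixes the first two and sends $\eta$ to $\eta-u$. So the quotients of $\cC$ and of $\cC'_M$ by these maps are both homotopy equivalent, via $\eta$, to the torus $(L_0\otimes\RR)/L_0$. We identify the cohomology of the torus with $\bigwedge^*(L_0\otimes\CC)$ by $\ell\mapsto(\ell,d\eta)$, and define
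$$
\res[\alpha]=(-2\pi i)^{-r}[\alpha^0].
$$
This map is given by integrals over compact sets, so it is continuous.

We compute it on $\cC'_M$, where $M$ exceeds the diagonal entries of $T$. By Lemma \ref{lem:walls}, the tuples which contribute there are
$$
x_k=a_ke_1+\xi_k,\qquad\xi_k=d_ke+\ell_k\qquad(1\leq k\leq r),
$$
with arbitrary $a_k,d_k\in\ZZ$ and with $\ell\in\mu\cap(L_0')^r$, $Q(\ell)=T$. The $\xi_k$ are linearly independent, so $\prod_k\sum_{a_k}\delta((\xi_k,\re z)-a_k)$ has mean one. Moreover $(\xi_k,y)=h\cdot((\ell_k,\eta)-d_k)$. By \eqref{eq:residue} and \eqref{eq:xZ}, it follows that
$$
\cR_0(T,\mu)^0=(-2\pi i)^r\sum_\ell\ \bigwedge_{k=1}^r\ \sum_{d\in\ZZ}\delta\big((\ell_k,\eta)-d\big)\,(\ell_k,d\eta)
$$
on $\cC'_M$. A closed current on a torus is cohomologous to its average. The average of the wedge product above is $(\ell_1,d\eta)\wedge\dots\wedge(\ell_r,d\eta)$, which proves (1).

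(2) The vectors which define the facets of the Voronoi cell of $L_0$ span $L_0\otimes\RR$. Choose $r$ independent ones $b_1,\dots,b_r$. Then $\ell_k=b_k/3$ lies in $L_0'$ and in the interior of the cell, so it is the only vector of its norm in $\ell_k+L_0$. For the corresponding $(T,\mu)$, the sum in (1) has a single term, and this term is nonzero.

(3) Every positive definite even unimodular lattice $L_0$ of rank $n-2$ satisfies $L\cong2U\oplus L_0$. By (1), the functional $P\circ\res$ sends the generating series to \eqref{eq:alternating}. By Böcherer's theorem, the map from functionals to cusp forms in Theorem \ref{MTH1} is surjective. Hence every relation among the residue classes holds for the Fourier coefficients of all cusp forms.
\end{proof}

\begin{example}
Let $L$ be unimodular of signature $(26,2)$. Chenevier and Ta\"ibi \cite{CT20} proved that $S_{13}(\mathrm{Sp}_{2r}(\ZZ))$ has dimension one for $r=8,12,16,24$ and is zero otherwise. They showed in \cite{CT19} that the four forms are of the shape \eqref{eq:alternating}, with $L_0$ the Leech lattice. By Theorems \ref{MTH1} and \ref{MTH3}(1), the residue classes in $H^r(X_\Gamma,\cL^r)$ span a line for $r=8,12,16$, and they all vanish for the other values $1\leq r\leq23$.
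\end{example}

\section{A converse theorem for additive lifts}\label{sec:converse}
We need two results of Borcherds. The first is the equivalence of conditions (3) and (4) in Theorem \ref{MTH2}, which is an instance of Serre duality (\cite[Theorem 3.1]{Bor99}, see also \cite[Theorem 1.17]{Bru02}). The second is \cite[Theorems 6.2 and 14.3]{Bor98}: the suitably normalized additive lift of a form as in (3) is a meromorphic modular form of weight $k$ for $\tO(L)$, with the polar part in (2).

The input of an additive lift can be read off from its first Fourier--Jacobi coefficient (see \cite{Bor95} and \cite[\S3.2]{WW21}). We show that the singular terms of this coefficient depend only on the polar part.

\begin{proof}[Proof of Theorem \ref{MTH2}]
The current in (1) is locally $\db$ of the principal value of the polar part in (2). An invariant distribution $F$ solves $\db F=\sum c(m,\mu)\cR_{k-1}(m,\mu;1)$ exactly when it differs locally from this principal value by a holomorphic function. Thus (1) and (2) are equivalent. By the results just quoted, it remains to prove that (2) implies (3). The last sentence of the theorem then follows, since two forms with the same polar part differ by a holomorphic form.

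Let $F$ be as in (2). By averaging, we may assume that $\Gamma=\tO(L)$. Choose $M$ such that $c(m,\mu)=0$ for $m>M$, and write $c(\xi)=c(Q(\xi),\xi)$.

\emph{Step 1: removing the poles near the cusp.} Let $g_k(w)=\sum_{a\in\ZZ}(w-a)^{-k}$, with $g_1(w)=\pi\cot\pi w$. For $\im w>0$, the Lipschitz formula reads
\begin{equation}\label{eq:Lipschitz}
g_k(w)+\pi i\,\delta_{k,1}=C_k\sum_{t\geq1}t^{k-1}\ee(tw),\qquad C_k=\frac{(-2\pi i)^k}{(k-1)!}.
\end{equation}
Fix $y_0\in\cC$ which is not orthogonal to any nonzero vector of $K'$, and put
$$
G(z)=\sum_{\xi\in K',\ Q(\xi)>0}c(\xi)\Big(g_k((\xi,z))+\pi i\,\delta_{k,1}\operatorname{sgn}(\xi,y_0)\Big).
$$
The form $Q(\xi)+(\xi,y)^2/(2|Q(y)|)$ is positive definite in $\xi$. So $|(\xi,y)|$ grows linearly in $\|\xi\|$ for $0<Q(\xi)\leq M$, locally uniformly in $y$. By \eqref{eq:Lipschitz}, the series $G$ converges to a meromorphic function. It is periodic under $K$, and it is invariant under the maps \eqref{eq:Eichler} up to an additive constant.

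By \eqref{eq:xZ} and Lemma \ref{lem:walls}, the function $F-G$ is holomorphic on the tube over the connected set $\cC_M$. It has a Fourier expansion $\sum_{\xi\in K'}A(\xi)\ee((\xi,z))$ there, and $A(E_{e',u}\xi)=A(\xi)$.

\emph{Step 2: $A(\xi)=0$ when $Q(\xi)>0$.} This is Koecher's argument. The linear form $(\xi,\cdot)$ takes both signs on the boundary of $\cC$, where the rational rays are dense. So there is an isotropic $e'\in K\cap\overline\cC$ with $(\xi,e')<0$. As $n\geq3$, we can choose $u\in K$ orthogonal to $e'$ with $Q(u)>0$. For $y\in\cC_M$ we have $(e',y)<0$, and therefore
$$
(E_{e',tu}\xi,y)=-t^2Q(u)(\xi,e')(e',y)+O(t)\longrightarrow-\infty\qquad(t\to\infty).
$$
The terms of the Fourier series are bounded, so $A(\xi)=0$.

\emph{Step 3: the first Fourier--Jacobi coefficient.} By Lemma \ref{lem:walls}, the polar part of $F$ over $\cC_M'$ does not involve $\omega$. Hence $(2\pi i)^{-1}\partial F/\partial\omega$ is holomorphic there. Let $\phi(\sigma,\fz)$ be the coefficient of $\ee(\omega)$ in its Fourier expansion. Then $\phi$ is holomorphic on $\HH\times(L_0\otimes\CC)$, and on a dense open set it is the coefficient of $\ee(\omega)$ in $F$. So it obeys the transformation laws of a Jacobi form of weight $k$ and index $L_0$. Its theta decomposition
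$$
\phi(\sigma,\fz)=\sum_{\mu\in L_0'/L_0}\phi_\mu(\sigma)\sum_{\ell\in\mu}\ee\big(Q(\ell)\sigma+(\ell,\fz)\big)
$$
defines a holomorphic function $\sum\phi_\mu\fe_\mu$ on $\HH$ which transforms with weight $k+1-n/2$ under $\bar\rho_L$.

Let $m>0$. The coefficient of $\ee(-m\sigma)$ in $\phi_\mu$ is the Fourier coefficient of $F$ at $\xi=-de-f+\ell$, where $\ell\in\mu$ and $d=Q(\ell)-m$. We compute it at a generic $y\in\cC_M'$ with $\im\omega$ so large that $(\xi,y)>0$. Since $Q(\xi)=m$, Step 2 allows us to replace $F$ by $G$. The vector $\xi$ is primitive in $K'$, so only the terms $\pm\xi$ of $G$ contribute. By \eqref{eq:Lipschitz} the coefficient is $2C_k\,c(m,\mu)$. Hence $(2C_k)^{-1}\sum\phi_\mu\fe_\mu$ is weakly holomorphic and has the principal part required in (3).
\end{proof}

The next proof uses the restriction of the leading polar coefficient to a hyperplane, as in \cite[Lemma 2.3]{WW21}.

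\begin{corollary}\label{cor:disjoint}
Let $\cH$ be a finite union of $\tO(L)$-orbits of hyperplanes $\cD_x$, $x\in L'$, and assume that these hyperplanes are pairwise disjoint. Let $1\leq k<(n-1)/2$. Then every meromorphic modular form $F$ of weight $k$ for $\tO(L)$ which is holomorphic outside $\cH$ is the sum of an additive lift and a holomorphic modular form.
\end{corollary}
\begin{proof}
Let $x\in L'$ be primitive, and suppose that $F$ has a pole of order $d\geq1$ on $\cD_x$. The restriction of $(x,Z)^dF$ to $\cD_x$ is a nonzero holomorphic modular form of weight $k-d$ on a domain of dimension $n-1\geq3$. This weight is below the singular weight $(n-3)/2$. So $d=k$ and the restriction is a constant $b_x$. The function $F-b_x(x,Z)^{-k}$ is invariant under the stabilizer of $x$ and has a pole of order less than $k$ on $\cD_x$. By the same argument it has no pole there.

Put $b_x=0$ if $F$ has no pole on $\cD_x$. By Eichler's criterion \cite[Proposition 3.3]{GHS09}, $b_x$ depends only on $m=Q(x)$ and $\mu=x+L$. We solve $2\sum_{t\geq1}t^{-k}c(t^2m,t\mu)=b(m,\mu)$ by descending induction on $m$. Then $F$ satisfies condition (2) of Theorem \ref{MTH2}.
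\end{proof}

\begin{example}
Let $L=2U\oplus2E_8\oplus A_1$, so that $n=19$, and let $\cH$ consist of the hyperplanes with $Q(x)=1/4$. They are pairwise disjoint, because the inner products of these vectors lie in $\frac12+\ZZ$. There are no nonzero holomorphic forms of weight $1\leq k\leq8$. By Corollary \ref{cor:disjoint}, the forms of these weights with poles on $\cH$ correspond to weak Jacobi forms of weight $k-8$ and index one. By \cite{EZ85}, the spaces of weights $2,4,6,8$ thus have dimensions $0,0,1,1$.

By \cite{Loo03}, the forms of weight $2d$ with poles on $\cH$ are the invariants of degree $d$ of ternary sextics. We recover the classical numbers of invariants of degree at most $4$, and we see that the invariants of degrees $3$ and $4$ are additive lifts.
\end{example}

\section{Rings of modular forms which are not Cohen--Macaulay}\label{sec:CM}
The class which we use is the obstruction to finding a form of weight two with equal double poles along all roots.

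\begin{proof}[Proof of Theorem \ref{MTH4}]
We have $n=18+\rk N$, and the theta series $\theta_N=\sum_{\ell\in N'}q^{Q(\ell)}\fe_\ell$ is a modular form of weight $\frac12\rk N$ for $\rho_L$. Let $D=q\,d/dq$, and let $E_6=1-504q+\cdots$ be the Eisenstein series. The Rankin--Cohen bracket
$$
g=6E_6\,D\theta_N-\tfrac12(\rk N)\,\theta_N\,DE_6
$$
is a cusp form for $\rho_L$ of weight $\frac12\rk N+8=n/2-1$. Its coefficient of $q\,\fe_0$ is
$$
6\,\#\{\ell\in N:\ Q(\ell)=1\}+252\rk N>0 .
$$
By Theorem \ref{MTH2} with $k=2$, the class of $\cR_1(1,0;1)$ is nonzero for $\Gamma\cap\tO(L)$. This current is invariant under $\Orth^+(L)$, so it defines a nonzero element of $H^1(X_\Gamma,\cL^2)$.

Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index. By \cite{BB66}, the $\CC^\times$-bundle $\Gamma'\backslash\cA$ over $X_{\Gamma'}$ is open in $\Spec M_*(\Gamma')$, and its complement has dimension at most $2$. Dividing by $\Gamma/\Gamma'$, we find that $Y=\Gamma\backslash\cA$ is open in $\Spec M_*(\Gamma)$, with complement $B$ of codimension at least $n-1\geq3$. In the Zariski topology,
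$$
H^2_B(M_*(\Gamma))=H^1(Y,\mathcal O_Y)=\bigoplus_{k\in\ZZ}H^1(X_{\Gamma'},\cL^k)^{\Gamma/\Gamma'} .
$$
By Lemma \ref{lem:finite}, the summand with $k=2$ is $H^1(X_\Gamma,\cL^2)\neq0$. If $M_*(\Gamma)$ satisfied $(S_3)$, it would have depth at least $3$ at every prime in $B$, and the left side would vanish.
\end{proof}

\end{document}
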